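# Exact travelling solitary waves on the lattice and the failure of Weinstein's dispersion conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the discrete nonlinear Schrödinger equation $i\dot u+\Delta u+|u|^{2\sigma}u=0$ on $\mathbb Z$ has exact, exponentially localized travelling waves for every $\sigma>0$, including the cubic case. Their $\ell^r$ norm can be made arbitrarily small whenever $\sigma<3r/2$. It follows that all small $\ell^2$ solutions disperse if and only if $\sigma\ge3$, whereas Weinstein's conjecture of 1999 predicts $\sigma\ge2$. So the slow linear decay caused by lattice caustics determines the true nonlinear threshold. We also show that the conjecture, with its stated mass threshold, fails in every dimension.

## 1. Introduction

### 1.1. The question and what was known

Linear waves on $\mathbb Z^d$ decay more slowly than on $\mathbb R^d$, because the dispersion relation has degenerate points. Stefanov and Kevrekidis [SK] found the sharp rate $t^{-d/3}$ for the Schrödinger equation. For the Klein–Gordon equation, the sharp rates are due to [SK] for $d=1$, Borovyk–Goldberg [BG] for $d=2$, and Cuenin–Ikromov [CI] for $d=3,4$. Higher dimensions are covered by the methods of Bi–Cheng–Hua [BCH] and You–Zhan [YZ].

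A main purpose of these estimates, in both [SK] and [CI, §1.4], is to decide when small solutions of nonlinear lattice equations disperse. The model problem is

$$
i\dot u+\Delta u+|u|^{2\sigma}u=0,\qquad u(t)\in\ell^2(\mathbb Z^d),\quad \sigma>0. \tag{1}
$$

Solutions are global and conserve the mass $\|u\|_{\ell^2}^2$. A solution *disperses* if $\|u(t)\|_{\ell^p}\to0$ as $|t|\to\infty$ for every $p>2$.

Weinstein [W2] proved that there is a positive mass threshold $\mathcal M_*$ for the existence of ground states exactly when $\sigma\ge2/d$. He proposed the following.

**Conjecture** [W2]. *Every solution of (1) with mass less than $\mathcal M_*$ disperses.*

The best positive results I know are these.

- Sufficiently small $\ell^2$ data disperse if $\sigma\ge3/d$ [SK]. Analogues for the Klein–Gordon equation are in [CI].
- For one-dimensional chains, small $\ell^1$ data disperse if the nonlinearity has degree greater than $4$, that is, $\sigma>3/2$ (Mielke–Patz [MP]).

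This leaves open whether the gap $2/d\le\sigma<3/d$ is real or an artefact of Strichartz estimates.

The answer turns on another long-standing question: does (1) on $\mathbb Z$ have travelling solitary waves? By a *travelling solitary wave* of speed $c\ne0$ we mean a nonzero solution

$$
u_n(t)=e^{i(\kappa n-\Omega t)}\psi(n-ct),\qquad \psi\in C^1(\mathbb R)\ \text{exponentially decaying}. \tag{2}
$$

All $\ell^p$ norms of such a solution are periodic in time, so it does not disperse.

The obstruction is that a moving wave always resonates with a linear wave. Formal asymptotics show that small one-humped pulses of the cubic equation therefore radiate [OB]. Bernier and Faou [BF] constructed approximate travelling waves that persist for long finite times. Two-humped solitons of the third-order NLS equation were found numerically and by formal asymptotics [KLST, CA, YA]. Pelinovsky and Rothos [PR] derived that equation as a normal form for the cubic lattice near $c=2$, and so predicted two-humped lattice waves. A persistence theory, under spectral assumptions checked numerically, is in [PMC]. I know of no earlier existence proof for (1), for any $\sigma$.

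### 1.2. Results

Let $y_1\approx4.493$ be the first positive root of $\tan y=y$, and put $c_*=2/\sqrt{1+y_1^2}\approx0.434$. The maximal group velocity of (1) on $\mathbb Z$ is $2$.

**Theorem 1.** *Let $d=1$ and $\sigma>0$. For every $c$ with $c_*<|c|<2$, equation (1) has a sequence of travelling solitary waves of speed $c$ whose amplitudes tend to zero.*

Near the caustic we can construct very small waves for general dispersion relations. For $h(\xi)=\sum_jh_je^{ij\xi}$, write $(h(D)u)_n=\sum_jh_ju_{n+j}$.

**Theorem 2.** *Let $h$ be real-valued, real-analytic and $2\pi$-periodic. Suppose $h'$ attains its maximum at a point $\kappa_0$ with $h'''(\kappa_0)\ne0$. Let $0<\sigma<3r/2$. Then, for either sign, the equation*

$$
i\dot u=h(D)u\pm|u|^{2\sigma}u\qquad\text{on }\mathbb Z
$$

*has travelling solitary waves for which $\sup_t\|u(t)\|_{\ell^r}$ is arbitrarily small.*

The hypothesis holds for $h(D)=-\Delta$. It also holds for the Klein–Gordon symbol $h(D)=\sqrt{1-\Delta}$: differentiating $hh'=\sin\xi$ twice gives $h'''=-h'$ wherever $h''=0$.

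**Theorem 3 (sharp threshold).** *Let $d=1$ and $1<r\le2$. All solutions of (1) with sufficiently small data in $\ell^r$ disperse if and only if $\sigma\ge3r/2$. For $r=1$, they all disperse if $\sigma>3/2$, and they do not all disperse if $\sigma<3/2$.*

Thus for $2\le\sigma<3$ Weinstein's conjecture is false, and it remains false if $\mathcal M_*$ is replaced by any smaller positive number. For (1) on $\mathbb Z$, the exponents of [SK] and [MP] cannot be lowered. The cubic equation has non-dispersing solutions of arbitrarily small $\ell^1$ norm.

For the specific constant $\mathcal M_*$, a much more elementary argument settles all remaining cases.

**Theorem 4.** *For every $d\ge1$ and $\sigma\ge2/d$, equation (1) has a nonzero standing wave of mass strictly less than $\mathcal M_*$.*

The following questions are not settled here:

- dispersion for sufficiently small mass when $d\ge2$ and $2/d\le\sigma<3/d$;
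- the endpoint $r=1$, $\sigma=3/2$;
- the stability of our waves;
- the second-order Klein–Gordon chain, where there are two resonances instead of one.

### 1.3. Method

A single small soliton emits radiation, measured by a real number $\gamma$. One expects $\gamma$ to be exponentially small, but we never compute it or bound it from below. If $\gamma=0$, we already have a solitary wave. If $\gamma\ne0$, we place two solitons at distance about $2\log(1/|\gamma|)$. Their mutual repulsion then balances the attraction produced by the radiation between them. The two emitted waves cancel at infinity when their relative phase is right. That phase tends to infinity with the resonant frequency, so a topological argument gives exact cancellation infinitely often.

The physical picture comes from [CA] and from the theory of multi-round homoclinic orbits to a saddle-centre [MHO]. Isolating the resonance by a solvability condition goes back to Beale [B]. Exponential weights are used for related purposes in [PW, PMC]. The new ingredients are the alternative on $\gamma$ and exact flux identities whose errors are small relative to the unknown $\gamma$.

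## 2. The profile equation

Write $\hat f(\xi)=\int e^{-ix\xi}f(x)\,dx$, $D=-i\partial_x$ and $N(z)=|z|^{2\sigma}z$. We regard $N$ as a $C^1$ map of $\mathbb R^2$, with $|N'(z)|\le(2\sigma+1)|z|^{2\sigma}$. All function spaces are regarded as real vector spaces. The function

$$
Q(x)=\big((\sigma+1)\operatorname{sech}^2\sigma x\big)^{1/(2\sigma)}
$$

solves $-Q''+Q=N(Q)$.

Let $\Sigma$ be an open horizontal strip containing $\mathbb R$. Let $q_\varepsilon(y)$ be jointly continuous on $[0,\varepsilon_0]\times\Sigma$, holomorphic in $y$, and real for real $y$. Assume:

- **(H1)** $q_\varepsilon(0)=q_\varepsilon'(0)=0$ and $q_\varepsilon''(0)=2$.
- **(H2)** $q_0$ has exactly one nonzero real zero $y_0$, which is simple and positive.
- **(H3)** $|q_\varepsilon(y)|\ge c_0|y|$ for $y\in\Sigma$ with $|y|\ge C_0$, where $c_0,C_0>0$ are independent of $\varepsilon$.

Put $p_\varepsilon(\xi)=1+\varepsilon^{-2}q_\varepsilon(\varepsilon\xi)$.

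**Theorem 5.** *There are $\varepsilon_j\downarrow0$, $L_j\ge0$ and $\phi_j\in H^1(\mathbb R)$ such that*

$$
p_{\varepsilon_j}(D)\phi_j=N(\phi_j) \tag{3}
$$

*and, with $C$ independent of $j$,*

$$
|\phi_j(x)|\le Ce^{-\frac12||x|-L_j|},\qquad \sup_x\big||\phi_j(x)|-Q(|x|-L_j)\big|\to0. \tag{4}
$$

Sections 3–6 prove Theorem 5. We first deduce Theorems 1 and 2.

Take $\kappa$ with $c=h'(\kappa)\neq0$ and $h''(\kappa)>0$, and take $a>0$. Put

$$
P_\kappa(z)=h(\kappa+z)-h(\kappa)-h'(\kappa)z,\qquad
q(y)=\frac{2P_\kappa(ay)}{a^2h''(\kappa)},\qquad
\mu=\tfrac12h''(\kappa)a^2\varepsilon^2 .
$$

With $\Omega=h(\kappa)-\mu$, the ansatz (2) solves $i\dot u=h(D)u-N(u)$ provided $(\mu+P_\kappa(D))\psi=N(\psi)$. The substitution

$$
\psi(x)=\mu^{1/(2\sigma)}\phi(a\varepsilon x) \tag{5}
$$

turns this into (3). Condition (H1) is automatic. Since $c\ne0$, the equation expresses $\psi'$ through $N(\psi)$ and translates of $\psi$. So an $H^1$ solution is $C^1$.

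**Proof of Theorem 1.** By reflection, assume $c>0$. Take $h=2-2\cos\xi$, $a=1$, and $\kappa\in(0,\pi/2)$ with $c=2\sin\kappa$. Then

$$
q(y)=2(1-\cos y)-2(y-\sin y)\tan\kappa
$$

is independent of $\varepsilon$, satisfies (H3), and is positive for $y<0$. Its positive zeros solve $\Lambda(y)=\tan\kappa$, where $\Lambda=(1-\cos y)/(y-\sin y)$. With $s=y/2$,

$$
(y-\sin y)^2\Lambda'(y)=4\sin s\,(s\cos s-\sin s).
$$

So $\Lambda'<0$ on $(0,2\pi)$, where $\Lambda$ decreases from $\infty$ to $0$. Beyond $2\pi$, the local maxima occur where $\tan s=s$, and there $\Lambda=1/s\le1/y_1$. The condition $c>c_*$ says that $\tan\kappa>1/y_1$. Hence (H2) holds, and Theorem 5 and (5) give the result. ∎

**Proof of Theorem 2.** Complex conjugation reverses the sign of the nonlinearity and replaces $h(\xi)$ by $-h(-\xi)$. This preserves the hypothesis, so we treat the minus sign.

We have $h'(\kappa_0)>0$, $h''(\kappa_0)=0$ and $h'''(\kappa_0)<0$. For a large fixed integer $n_0$, take $a=\varepsilon^{n_0}$ and $\kappa=\kappa_0-a$. Then $h''(\kappa)=a|h'''(\kappa_0)|(1+O(a))$. By Taylor's formula, the resulting $q_\varepsilon$ converges locally uniformly to $q_0(y)=y^2-y^3/3$, which satisfies (H2).

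The function $P_{\kappa_0}$ is strictly decreasing on $\mathbb R$, has a triple zero at $0$, and equals $-h'(\kappa_0)z+O(1)$ in a strip. Hence $|P_{\kappa_0}(z)|\ge c_1\min(|z|^3,|z|)$ in a thinner strip. Also

$$
P_\kappa(ay)=P_{\kappa_0}(a(y-1))-P_{\kappa_0}(-a)-ayP_{\kappa_0}'(-a).
$$

Therefore

$$
|q_\varepsilon(y)|\ge c_2\min\big(|y-1|^3,\ a^{-2}|y-1|\big)-C(1+|y|),
$$

which gives (H3) for small $\varepsilon$.

Apply Theorem 5. Since $\mu\asymp a^3\varepsilon^2$, (4) and (5) give

$$
\sup_t\sum_n|u_n(t)|^r\le C\,\frac{\mu^{r/(2\sigma)}}{a\varepsilon}
\le C\,a^{\frac{3r}{2\sigma}-1}\,\varepsilon^{\frac r\sigma-1}.
$$

As $3r>2\sigma$, this tends to zero along $\varepsilon=\varepsilon_j$ if $n_0$ is large enough. ∎

## 3. Linear preliminaries

Fix $\nu\in(0,1/8)$ with $(1+\sigma)(1-2\nu)>1$, and set $\beta=1-\nu/2$ and $\eta=1-2\nu$. Then

$$
\tfrac12<\eta<\beta<1,\qquad 2\beta>\beta+\nu>1,\qquad (1+\sigma)\eta>1,\qquad 2\sigma\eta>\nu. \tag{6}
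$$

In Sections 3–6, $\varepsilon$ is small and is usually suppressed in the notation. Limits and $o(\cdot)$ refer to $\varepsilon\to0$. Constants do not depend on $\varepsilon$.

**Lemma 6.** *In $|\operatorname{Im}\xi|\le3$, the symbol $p$ has exactly three zeros: $\zeta=\vartheta-i\lambda$, its conjugate, and a real zero $k$. They are simple and continuous in $\varepsilon>0$. With $\rho=1/p'(k)$,*

$$
\zeta\to-i,\qquad p'(\zeta)\to-2i,\qquad \varepsilon k\to y_0,\qquad \rho=O(\varepsilon),\qquad \rho k\to-b^2 \tag{7}
$$

*for some $b>0$. For each fixed $\delta>0$ and small $\varepsilon$, on the set $|\operatorname{Im}\xi|\le2$, $|\xi\pm i|\ge\delta$,*

$$
\frac1{|p(\xi)|}\le C_\delta\Big(\frac1{1+|\xi|^2}+\frac{\varepsilon}{|\xi-k|}\Big). \tag{8}
$$

*Proof.* By (H2) and (H3), there is a closed strip around $\mathbb R$ in which $q_0$ vanishes only at $0$ and $y_0$. By Hurwitz's theorem and (H3), $\varepsilon^2+q_\varepsilon$ has exactly three zeros in this strip. Two tend to $0$. One tends to $y_0$, and it is real by conjugation symmetry; call it $\varepsilon k$.

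By (H1) and Cauchy's estimates, $p\to1+\xi^2$ locally uniformly. This identifies the other two zeros as $\varepsilon\zeta$ and $\varepsilon\bar\zeta$. We have $\rho=\varepsilon/q_\varepsilon'(\varepsilon k)$, and $q_0'(y_0)<0$ because $q_0>0$ on $(0,y_0)$. So (7) holds with $b^2=-y_0/q_0'(y_0)$.

Divide $\varepsilon^2+q_\varepsilon(y)$ by its three linear factors. By the maximum principle, the quotient converges locally uniformly to a function without zeros in the strip. Together with (H3), this bounds its modulus below by $c(1+|y|)^{-2}$. Hence

$$
|p(\xi)|\ge c\,\frac{|\xi-\zeta|\,|\xi-\bar\zeta|\ \varepsilon|\xi-k|}{(1+\varepsilon|\xi|)^2}.
$$

Treating $|\xi|\le k/2$ and $|\xi|\ge k/2$ separately gives (8). ∎

Define the kernels $K_0$, $K$ and $G$ by

$$
K_0(x)=\tfrac12e^{-|x|},\qquad \hat K(\xi)=\frac1{p(\xi)}-\frac\rho{\xi-k},\qquad G(x)=K(x)-i\rho\,\mathbf 1_{x<0}\,e^{ikx}.
$$

Thus $G$ is the fundamental solution of $p(D)$ that decays to the right.

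Let $X$ and $Y_s$ be the Banach spaces of continuous complex functions on $\mathbb R$ with norms

$$
\|f\|_X=\sup e^{\beta|x|}|f(x)|,\qquad \|f\|_s=\sup e^{sx}|f(x)|.
$$

Write $Y=Y_\beta$ and $Sf(x)=\overline{f(-x)}$. An integrable $f$ satisfies $Sf=f$ exactly when $\hat f$ is real on $\mathbb R$.

Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,-1]$ and $\chi(x)+\chi(-x)=1$. For $f\in X$, put

$$
Tf(x)=G*f(x)+i\rho\,\hat f(k)\,\chi(-x)e^{ikx}. \tag{9}
$$

**Lemma 7.**

(a) *For $s\in\{\nu,\beta\}$, convolution with $G$ is bounded on $Y_s$. In operator norm, it is continuous in $\varepsilon>0$ and tends to convolution with $K_0$.*

(b) *The same holds for $T$ on $X$, and $TS=ST$.*

(c) *If $f\in X$ and $\hat f(k)=0$, then $\phi=G*f$ lies in $X\cap H^1$ and $p\hat\phi=\hat f$.*

*Proof.* Fix $\beta'\in(\beta,1)$. The function $\hat K$ is holomorphic in $|\operatorname{Im}\xi|\le\beta'$ and is $O(1/|\xi|)$ at infinity there. On the lines $\operatorname{Im}\xi=\pm\beta'$, the function $\varepsilon/|\xi-k|$ has $L^2$ norm $O(\varepsilon)$. By (8) and dominated convergence, $\hat K\to(1+\xi^2)^{-1}$ in $L^2$ of these lines. Plancherel's theorem and the Cauchy–Schwarz inequality give

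$$
\|e^{\beta|x|}(K-K_0)\|_{L^1}\to0 .
$$

The same argument gives continuity in $\varepsilon>0$ in this norm. The other part of $G$, multiplied by $e^{sx}$, has $L^1$ norm $|\rho|/s$ and is continuous in $\varepsilon$ in $L^1$. This proves (a).

The operator $f\mapsto Tf-K*f$ has kernel

$$
i\rho\,e^{ik(x-y)}\,t(x,y),\qquad t(x,y)=\chi(-x)\mathbf 1_{y<x}-\chi(x)\mathbf 1_{y>x}.
$$

Moreover,

$$
\sup_x e^{\beta|x|}\int(1+|x-y|)\,|t(x,y)|\,e^{-\beta|y|}\,dy<\infty .
$$

So this operator has norm $O(|\rho|)$ on $X$ and is continuous in $\varepsilon$. Since $t(-x,-y)=-t(x,y)$ and $\hat K$ is real on $\mathbb R$, the operator $T$ commutes with $S$. This proves (b).

In (c), $\phi=Tf\in X$. For $0<\operatorname{Im}\xi<\beta$ we have $\hat G=1/p$, so $p\hat\phi=\hat f$ there, and on $\mathbb R$ by continuity. By (H3), $\xi\hat\phi\in L^2$. ∎

Let $\mathcal Aw=w-K_0*(N'(Q)w)$. Fix a nonzero, even, nonnegative $\omega\in C_c^\infty(-1,1)$. For $m=(m_0,m_1)\in\mathbb R^2$, put

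$$
Z_m(x)=(im_0+m_1x)\,\omega(x).
$$

Note that

$$
\int\omega Q>0,\qquad\int x\,\omega Q'<0. \tag{10}
$$

**Lemma 8.** *The operator $\mathcal A$ is invertible on $X_S=\{w\in X:Sw=w\}$. Its kernel in $Y$ is spanned by $iQ$ and $Q'$. If $Y^0$ is a closed complement of this kernel, then*

$$
\mathcal B(w,m)=\mathcal Aw-K_0*Z_m
$$

*is an isomorphism from $Y^0\times\mathbb R^2$ onto $Y$.*

*Proof.* On both $X$ and $Y$, the map $w\mapsto K_0*(N'(Q)w)$ gains one derivative and a factor $e^{-\delta|x|}$, for $0<\delta<\min(2\sigma,1-\beta)$. It is compact by the Arzelà–Ascoli theorem. So $\mathcal A$ is Fredholm of index zero on $X_S$ and on $Y$.

Suppose $w\in Y$ and $\mathcal Aw=K_0*Z_m$. Then $w'\in Y$ and

$$
-w''+w-N'(Q)w=Z_m .
$$

Take the real $L^2$ pairing with the homogeneous solutions $iQ$ and $Q'$. The boundary terms vanish because $\beta<1$. By (10), $m=0$.

Now $\operatorname{Re}w$ solves the same scalar equation as $Q'$, and $\operatorname{Im}w$ solves the same one as $Q$. Both Wronskians are constant and tend to zero at $+\infty$. Hence $w\in\operatorname{span}(iQ,Q')$.

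This identifies the kernel and shows that $\mathcal B$ is injective. It has index zero, so it is an isomorphism. Finally, $S=-1$ on the kernel, so $\mathcal A$ is injective on $X_S$. ∎

## 4. One hump

The map $N:X_S\to X_S$ is $C^1$, and $Q=K_0*N(Q)$. By Lemma 7(b), Lemma 8 and the implicit function theorem, there is $U=U_\varepsilon\in X_S$, continuous in $\varepsilon$, with

$$
U=TN(U),\qquad \|U-Q\|_X\to0 .
$$

Define

$$
\gamma=\gamma(\varepsilon)=\widehat{N(U)}(k).
$$

This number is real because $SU=U$. It is continuous in $\varepsilon>0$, and it tends to zero by the Riemann–Lebesgue lemma. By (9),

$$
U=G*N(U)+i\rho\gamma\,\chi(-x)e^{ikx}. \tag{11}
$$

If $\gamma$ vanishes along a sequence $\varepsilon_j\downarrow0$, then Lemma 7(c) proves Theorem 5, with $\phi_j=U_{\varepsilon_j}$ and $L_j=0$.

**From now on we assume that $\gamma(\varepsilon)\ne0$ for all small $\varepsilon>0$.**

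## 5. Two humps

Let $M=\int e^{-x}N(Q)\,dx>0$. Introduce two parameters

$$
(\ell,\alpha)\in\Pi=\big[\tfrac12,2\big]\times\big[\tfrac{3\pi}8,\tfrac{5\pi}8\big],
$$

and define $L$ and $\theta$ by

$$
Me^{-\lambda L}=\ell\,b\,|\gamma|,\qquad \theta=\vartheta L+\alpha. \tag{12}
$$

All estimates below are uniform on $\Pi$. Since $L\to\infty$ and $\lambda\to1$, for fixed $s$ we have

$$
e^{-sL}=o(|\gamma|)\ \text{ if } s>1,\qquad |\gamma|=o(e^{-sL})\ \text{ if } s<1. \tag{13}
$$

We use coordinates centred at the right-hand hump. Put

$$
J=[-L-1,\infty),\qquad \chi_L(x)=\chi(x+L),\qquad Rg(x)=e^{-2i\theta}\,\overline{g(-x-2L)}.
$$

Then $\chi_L$ is supported in $J$, and

$$
\|Rg\|_s=\sup_y\,e^{-2s(y+L)}\,e^{sy}|g(y)|. \tag{14}
$$

We solve

$$
v=G*(g+Rg),\qquad\text{where } v=U+w,\quad g=\chi_LN(v)+Z_m. \tag{15}
$$

If $w\in Y$, then $g$ lies in $Y$ and is supported in $J$. So $g$ and $Rg$ lie in $X$.

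**Lemma 9.** *Equation (15) has a solution $(w,m)\in Y^0\times\mathbb R^2$, continuous in $(\varepsilon,\ell,\alpha)$, such that*

$$
\|w\|_\beta+|m|=o(|\gamma|),\qquad \sup_J|v-Q|=o(1).
$$

*Proof.* Let $\mathcal F(w,m)=U+w-G*(g+Rg)$. This is a $C^1$ map from $Y^0\times\mathbb R^2$ to $Y$, since the norm of $Y$ controls the supremum over $J$. By (11),

$$
\mathcal F(0,0)=i\rho\gamma\,\chi(-x)e^{ikx}+E,\qquad
E=G*\big[(1-\chi_L)N(U)-R(\chi_LN(U))\big]. \tag{16}
$$

Since $N(U)$ is bounded in $X$, Lemma 7(a) and (14) give $\|E\|_\beta\le Ce^{-2\beta L}$. As $\rho\to0$ and $2\beta>1$, we get $\|\mathcal F(0,0)\|_\beta=o(|\gamma|)$.

Consider the ball $\|w\|_\beta+|m|\le|\gamma|$. On it, $\sup_J|w|\le C|\gamma|e^{\beta L}=o(1)$ by (13). Hence $v\to Q$ uniformly on $J$, and $\chi_LN'(v)\to N'(Q)$ uniformly on $\mathbb R$. The derivative of $\mathcal F$ is

$$
(\dot w,\dot m)\mapsto\dot w-G*(\dot g+R\dot g),\qquad \dot g=\chi_LN'(v)\dot w+Z_{\dot m}.
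$$

By (14),

$$
\|R\dot g\|_\beta\le C\Big(\sup_{y\in J}e^{-2\beta(y+L)}|v(y)|^{2\sigma}\Big)\|\dot w\|_\beta+Ce^{-2\beta L}|\dot m| .
$$

The supremum is $o(1)$: for $y\le-L/2$ we have $v=o(1)$, and for $y\ge-L/2$ the exponential is at most $e^{-\beta L}$. By Lemma 7(a), $\mathcal F'=\mathcal B+o(1)$ in operator norm throughout the ball.

Therefore $\mathrm{id}-\mathcal B^{-1}\mathcal F$ maps the ball into itself and is a contraction with constant at most $1/2$. Its fixed point has norm $o(|\gamma|)$.

For fixed $(w,m)$, the value $\mathcal F(w,m)$ is continuous in the parameters. For the translation in $R$, this uses that $e^{-\beta y}g(y)$ is continuous and vanishes at infinity. The fixed point lies in the interior of the ball, so it is also continuous in the parameters. ∎

**Lemma 10.** *The solution of Lemma 9 satisfies*

$$
|v(x)|\le Ce^{-\eta|x|}\ \text{ on } J,\qquad \hat g(k)=\gamma\,(1+o(1)),\qquad \hat g(\zeta)=M+o(1).
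$$

*Proof.* We first improve the bound on $w$ to the left of the origin. Put

$$
W=\sup_Je^{\nu x}|w(x)|<\infty,\qquad g_1=\chi_L\big(N(v)-N(U)\big)+Z_m .
$$

Equation (15) reads $w=G*(g_1+Rg_1)-\mathcal F(0,0)$. By (16), (6) and (13),

$$
\sup_Je^{\nu x}|\mathcal F(0,0)|\le C|\rho\gamma|+Ce^{-2\beta L}e^{(\beta-\nu)L}=o(|\gamma|).
$$

Since $g_1$ is supported in $J$, (14) gives $\|Rg_1\|_\nu\le e^{2\nu}\|g_1\|_\nu$. By Lemma 7(a),

$$
W\le C_1\|g_1\|_\nu+o(|\gamma|).
$$

On $J$ we have

$$
|g_1|\le C(|U|+|v|)^{2\sigma}|w|+|Z_m|. \tag{17}
$$

Both $U$ and $v$ converge uniformly to $Q$ on $J$. So there is a fixed $A$ such that, for small $\varepsilon$, the coefficient of $|w|$ in (17) is at most $1/(2C_1)$ when $|x|\ge A$. For $|x|\le A$ we use Lemma 9. This gives $W\le W/2+o(|\gamma|)$, and so

$$
W=o(|\gamma|). \tag{18}
$$

For $x\ge0$ we have $|w|\le|\gamma|e^{-\beta x}$. For $-L-1\le x\le0$, (18) and (13) give

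$$
|w|\le e^{-(1-\nu)L}e^{\nu|x|}\le Ce^{-\eta|x|}.
$$

This proves the bound on $v$.

By (17), (18) and $2\sigma\eta>\nu$, we now have $\|g_1\|_{L^1}=o(|\gamma|)$. Also

$$
\|(1-\chi_L)N(U)\|_{L^1}\le Ce^{-(1+2\sigma)\beta L}=o(|\gamma|).
$$

Hence $\|g-N(U)\|_{L^1}=o(|\gamma|)$, which gives the formula for $\hat g(k)$.

Finally, $g\to N(Q)$ pointwise, and

$$
|g(x)|\le Ce^{-(1+2\sigma)\eta|x|},\qquad (1+2\sigma)\eta>1. \tag{19}
$$

Since $\zeta\to-i$, dominated convergence gives $\hat g(\zeta)\to M$. ∎

## 6. Flux identities and the proof of Theorem 5

Move the origin to the midpoint between the humps by setting

$$
\phi(x)=e^{i\theta}v(x-L),\qquad f_+(x)=e^{i\theta}g(x-L),\qquad F(\xi)=\hat f_+(\xi)=e^{i(\theta-L\xi)}\hat g(\xi).
$$

Then (15) becomes

$$
\phi=G*(f_++Sf_+),\qquad f_+=\chi N(\phi)+e^{i\theta}Z_m(\cdot-L). \tag{20}
$$

The function $f_+$ is supported in $[-1,\infty)$, so $F$ is holomorphic for $\operatorname{Im}\xi<\beta$. For $j=0,1$, define

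$$
\begin{aligned}
\mathcal J_j={}&\frac{\rho k^j}2|F(k)|^2-\operatorname{Re}\frac{\zeta^jF(\zeta)^2}{p'(\zeta)}\\
&+\frac1{2\pi}\operatorname{Im}\int_{\mathbb R-2i}\frac{\xi^jF(\xi)^2}{p(\xi)}\,d\xi+\frac j{2\sigma+2}\int\chi'\,|\phi|^{2\sigma+2}\,dx .
\end{aligned} \tag{21}
$$

These represent the fluxes of mass and momentum between the two humps.

By (8), $\xi^j/p(\xi)$ is bounded on $\mathbb R-2i$, uniformly in $\varepsilon$. By Plancherel's theorem, the third term in (21) is therefore $O(\|e^{-2x}f_+\|_{L^2}^2)$. By Lemma 9 and dominated convergence, $\mathcal J_0$, $\mathcal J_1$ and $\hat g(k)$ are continuous in $(\varepsilon,\ell,\alpha)$.

**Lemma 11.** *Let $\varepsilon$ be small. If $\operatorname{Re}F(k)=\mathcal J_0=\mathcal J_1=0$, then $\phi\in H^1$, $S\phi=\phi$ and $p(D)\phi=N(\phi)$.*

*Proof.* On $\mathbb R$, the Fourier transform of $f_++Sf_+$ is $2\operatorname{Re}F$, and it vanishes at $k$. By Lemma 7(c), $\phi\in X\cap H^1$ and $\hat\phi=2\operatorname{Re}F/p$. This function is real, so $S\phi=\phi$.

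We compute

$$
I_j=\operatorname{Im}\int f_+\,\overline{D^j\phi}\,dx,\qquad j=0,1,
$$

in two ways. By Plancherel's theorem,

$$
I_j=\frac1{2\pi}\int\xi^j\,\frac{2\operatorname{Re}F\,\operatorname{Im}F}{p}\,d\xi
=\frac1{2\pi}\operatorname{Im}\ \mathrm{p.v.}\!\int_{\mathbb R}\frac{\xi^jF^2}{p}\,d\xi .
$$

Shift the contour to $\mathbb R-2i$. The vertical sides contribute nothing in the limit, because $\xi^j/p$ stays bounded there and $F\to0$ uniformly by the Riemann–Lebesgue lemma. We collect half the residue at $k$ and the full residue at $\zeta$:

$$
\mathrm{p.v.}\!\int_{\mathbb R}\frac{\xi^jF^2}{p}
=\int_{\mathbb R-2i}\frac{\xi^jF^2}{p}-\pi i\,\rho k^jF(k)^2-2\pi i\,\frac{\zeta^jF(\zeta)^2}{p'(\zeta)} .
$$

Since $F(k)^2=-|F(k)|^2$, the number $I_j$ equals the sum of the first three terms of (21).

On the other hand,

$$
\operatorname{Im}\big(N(\phi)\bar\phi\big)=0,\qquad
\operatorname{Im}\big(N(\phi)\overline{D\phi}\big)=\frac{(|\phi|^{2\sigma+2})'}{2\sigma+2}.
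$$

Insert the formula for $f_+$ from (20) into $I_j$ and integrate by parts. Since $v\to Q$ uniformly on $[-1,1]$, we obtain

$$
\mathcal J_0=\operatorname{Im}\int Z_m\bar v=m_0\int\omega Q+o(1)|m|,
$$

$$
\mathcal J_1=-\operatorname{Re}\int Z_m'\bar v=m_1\int x\,\omega Q'+o(1)|m| .
$$

By (10), $\mathcal J_0=\mathcal J_1=0$ forces $m=0$. Since $S\phi=\phi$, we conclude that

$$
p(D)\phi=f_++Sf_+=\big(\chi(x)+\chi(-x)\big)N(\phi)=N(\phi).\qquad∎
$$

**Lemma 12.** *Uniformly on $\Pi$,*

$$
\frac{2\mathcal J_0}{b^2\gamma^2}=\ell^2\sin2\alpha+o(1),\qquad
\frac{2\mathcal J_1}{b^2\gamma^2}=-1-\ell^2\cos2\alpha+o(1).
$$

*Proof.* Choose $s$ with $1<s<\min(2,(1+2\sigma)\eta)$. By (19), $|f_+(x)|\le Ce^{s(x-L)}\mathbf 1_{x\ge-1}$. So

$$
\|e^{-2x}f_+\|_{L^2}^2\le Ce^{-2sL}=o(\gamma^2),
$$

and the third term of (21) is $o(\gamma^2)$. By Lemma 10 and (6), the fourth term is $O(e^{-2(1+\sigma)\eta L})=o(\gamma^2)$.

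By Lemma 10 and (12),

$$
|F(k)|^2=\gamma^2(1+o(1)),\qquad F(\zeta)=\ell\,b\,|\gamma|\,e^{i\alpha}(1+o(1)).
$$

By (7), $\rho\to0$, $\rho k\to-b^2$, $1/p'(\zeta)\to i/2$ and $\zeta/p'(\zeta)\to1/2$. Substituting into (21) proves the lemma. ∎

**Proof of Theorem 5.** For small $\varepsilon$, Lemma 12 gives the following signs on the sides of $\Pi$:

- $\mathcal J_0>0$ when $\alpha=3\pi/8$, and $\mathcal J_0<0$ when $\alpha=5\pi/8$;
- $\mathcal J_1<0$ when $\ell=1/2$, and $\mathcal J_1>0$ when $\ell=2$.

By Lemma 10, $\hat g(k)/\gamma$ is close to $1$. Using the principal argument, define the continuous function

$$
\Theta(\varepsilon,\ell,\alpha)=(k-\vartheta)L-\alpha-\operatorname{Arg}\big(\hat g(k)/\gamma\big).
$$

Since $\gamma$ is real,

$$
\operatorname{Re}F(k)=\gamma\,\big|\hat g(k)/\gamma\big|\cos\Theta .
$$

Both $k$ and $L$ tend to infinity, so $\Theta\to+\infty$ uniformly on $\Pi$.

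Fix any small $\varepsilon'>0$. Choose an integer $n$, and then $\varepsilon''\in(0,\varepsilon')$, such that

$$
\max_\Pi\Theta(\varepsilon',\cdot)<(n+\tfrac12)\pi<\min_\Pi\Theta(\varepsilon'',\cdot).
$$

Consider the three continuous functions $\Theta-(n+\frac12)\pi$, $\mathcal J_1$ and $\mathcal J_0$ on the box $[\varepsilon'',\varepsilon']\times\Pi$. They have opposite signs on the two $\varepsilon$-faces, the two $\ell$-faces and the two $\alpha$-faces, respectively. By the Poincaré–Miranda theorem, they have a common zero. At that point Lemma 11 gives a solution of (3).

As $\varepsilon'$ is arbitrarily small, we obtain a sequence $\varepsilon_j\downarrow0$. The estimates (4) follow from Lemmas 9 and 10 for $x\ge0$, and from $S\phi=\phi$ for $x\le0$. ∎

## 7. Proof of Theorem 3

The negative statements follow from Theorem 2. It remains to prove dispersion when $1\le r\le2$, $\sigma\ge3r/2$ and $\sigma>3/2$. The argument interpolates between those of [SK] and [MP].

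Put

$$
r_0=\min(2\sigma/3,\,2)\in(1,2],\qquad q=3r_0+1>4,\qquad \frac3A=\frac1{r_0}-\frac1q .
$$

Then $r\le r_0$, $q\le2\sigma+1$ and $q<A<\infty$. We use two known linear estimates:

$$
\|e^{it\Delta}f\|_{\ell^q}\le C|t|^{-\frac13(1-\frac1q)}\|f\|_{\ell^1}\qquad(q>4), \tag{22}
$$

$$
\|e^{it\Delta}f\|_{L^B_t\ell^q}\le C\|f\|_{\ell^2},\qquad \frac3B=\frac12-\frac1q . \tag{23}
$$

Estimate (22), as in [MP], follows by summing the classical Bessel bound

$$
|J_n(s)|\le Cs^{-1/4}\big(s^{1/3}+\big||n|-s\big|\big)^{-1/4},\qquad s\ge1 .
$$

Estimate (23) is the Strichartz estimate of [SK].

Apply Marcinkiewicz interpolation to the sublinear map $f\mapsto\|e^{it\Delta}f\|_{\ell^q}$, using (22) as a weak-type bound. This gives

$$
\|e^{it\Delta}f\|_{L^A_t\ell^q}\le C\|f\|_{\ell^{r_0}}\le C\|f\|_{\ell^r}.
$$

If $\|u(0)\|_{\ell^r}\le1$, conservation of mass gives $|u_n(t)|\le1$. Hence $\|N(u)\|_{\ell^1}\le\|u\|_{\ell^q}^q$. The exponents satisfy

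$$
1+\frac1A=\frac13\Big(1-\frac1q\Big)+\frac qA .
$$

Let $x(T)=\|u\|_{L^A([-T,T];\ell^q)}$. Duhamel's formula, (22) and the Hardy–Littlewood–Sobolev inequality give

$$
x(T)\le C\|u(0)\|_{\ell^r}+Cx(T)^q .
$$

For small data, a continuity argument yields $u\in L^A(\mathbb R;\ell^q)$. The function $t\mapsto\|u(t)\|_{\ell^q}$ is Lipschitz, because $\dot u$ is bounded in $\ell^2$. It therefore tends to zero. So does $\|u(t)\|_{\ell^\infty}$, and interpolation with the conserved mass gives dispersion. ∎

## 8. Proof of Theorem 4

On $\mathbb Z^d$, write

$$
\mathcal M(u)=\sum|u_n|^2,\qquad \mathcal D(u)=\langle-\Delta u,u\rangle,\qquad \mathcal V(u)=\sum|u_n|^{2\sigma+2}.
$$

Weinstein's threshold is the infimum of the masses at which the energy $\mathcal D-\mathcal V/(\sigma+1)$ takes negative values. Thus

$$
\mathcal M_*=\big((\sigma+1)\Gamma\big)^{1/\sigma},\qquad \Gamma=\inf_{u\ne0}\frac{\mathcal D\mathcal M^\sigma}{\mathcal V},
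$$

and $\Gamma>0$ for $\sigma\ge2/d$ [W2].

**Step 1.** *If $\mathcal V(u_j)=1$ and $\mathcal D(u_j)\to0$, then $\liminf\mathcal D(u_j)\mathcal M(u_j)^\sigma>\Gamma$.*

Suppose first that $\sigma>2/d$. Since $\|u_j\|_{\ell^\infty}\le1$, positivity of $\Gamma$ at the exponent $2/d$ gives

$$
1\le\sum|u_j|^{2+4/d}\le C\mathcal D\mathcal M^{2/d}.
$$

So $\mathcal M\to\infty$, and then $\mathcal D\mathcal M^\sigma\to\infty$.

Now let $\sigma=2/d$, and let $\Gamma_{\mathbb R}$ be the corresponding infimum on $H^1(\mathbb R^d)$. Let $\tilde u$ be the piecewise multilinear interpolant of $u$. Jensen's inequality gives $\|\tilde u\|_2^2\le\mathcal M$ and $\|\nabla\tilde u\|_2^2\le\mathcal D$. Comparison with the piecewise constant interpolant gives

$$
\|\tilde u\|_{L^{2\sigma+2}}\ge\|u\|_{\ell^{2\sigma+2}}-C\mathcal D^{1/2}.
$$

Hence the lower limit is at least $\Gamma_{\mathbb R}$.

It remains to show that $\Gamma<\Gamma_{\mathbb R}$. The infimum $\Gamma_{\mathbb R}$ is attained by a Schwartz function $\Phi$; see [W1] and [T, Appendix B]. For small $s>0$ and $y\in[0,1]^d$, test with $u_n=\Phi(s(n+y))$. Poisson summation gives $\mathcal M(u)=s^{-d}(\|\Phi\|_2^2+O(s^4))$, uniformly in $y$. Averaging $\Gamma\mathcal V\le\mathcal D\mathcal M^\sigma$ over $y$ gives

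$$
\Gamma\int|\Phi|^{2\sigma+2}\le\Big(\|\nabla\Phi\|_2^2-\frac{s^2}{12}\sum_{i=1}^d\|\partial_i^2\Phi\|_2^2+O(s^4)\Big)\|\Phi\|_2^{2\sigma}.
$$

So $\Gamma<\Gamma_{\mathbb R}$, and Step 1 follows.

**Step 2.** *Standing waves.* For $\tau>0$, let

$$
\mathcal S(\tau)=\inf\{\mathcal D(u)+\tau\mathcal M(u):\mathcal V(u)=1\}\ \ge\ \tau .
$$

This infimum is attained. Indeed, a minimizing sequence is bounded in $\ell^2$ and satisfies $1\le\|u_j\|_{\ell^\infty}^{2\sigma}\mathcal M(u_j)$. After translations, a subsequence has a nonzero weak limit $u_\tau$. With $t=\mathcal V(u_\tau)\in(0,1]$, the Brezis–Lieb lemma gives

$$
1\ge t^{1/(\sigma+1)}+(1-t)^{1/(\sigma+1)}.
$$

So $t=1$, and $u_\tau$ is a minimizer.

By the Euler–Lagrange equation, $e^{i\tau t}\mathcal S(\tau)^{1/(2\sigma)}u_\tau$ solves (1). The function $\mathcal S$ is concave, and $\mathcal S'(\tau)=\mathcal M(u_\tau)$ wherever it is differentiable. Hence

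$$
\mathcal E(\tau)=\frac{\sigma}{\sigma+1}\,\mathcal S(\tau)^{1+1/\sigma}
$$

is locally Lipschitz, and for almost every $\tau$ the derivative $\mathcal E'(\tau)$ is the mass of this standing wave.

**Step 3.** *Conclusion.* For each $u$ with $\mathcal V(u)=1$,

$$
\min_{\tau>0}\frac{\sigma\,(\mathcal D+\tau\mathcal M)^{1+1/\sigma}}{(\sigma+1)\,\tau}=\big((\sigma+1)\mathcal D\mathcal M^\sigma\big)^{1/\sigma}.
$$

So $\inf_\tau\mathcal E(\tau)/\tau=\mathcal M_*$. The quotient $\mathcal E(\tau)/\tau$ tends to infinity as $\tau\to\infty$.

It cannot tend to $\mathcal M_*$ along a sequence $\tau_j\to0$. Otherwise $\mathcal D(u_{\tau_j})\to0$ and $\mathcal D(u_{\tau_j})\mathcal M(u_{\tau_j})^\sigma\to\Gamma$, contradicting Step 1.

Therefore $\mathcal E(\tau_0)=\mathcal M_*\tau_0$ for some $\tau_0>0$, and $\mathcal E(\tau_1)>\mathcal M_*\tau_1$ for some $\tau_1\in(0,\tau_0)$. It follows that

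$$
\int_{\tau_1}^{\tau_0}\mathcal E'(\tau)\,d\tau<\mathcal M_*(\tau_0-\tau_1).
$$

By Step 2, some standing wave has mass less than $\mathcal M_*$. ∎
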